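\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbf R}}
\def\SS{{\mathbf S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title{Sharp quantitative uniqueness for mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

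\begin{document}

\begin{abstract}
We prove the effective uniqueness theorem of Colding and Minicozzi with the optimal exponent $1/3$ and, for the length of the flow, the optimal constant. The length bound holds for Brakke flows in any codimension and needs no entropy bound. It comes from a Lojasiewicz inequality, with no error term, for all integral varifolds weakly close to a cylinder.
\end{abstract}

\maketitle

\section{Introduction}

Near the origin in space-time, an $n$-dimensional mean curvature flow (MCF) $M_s\subset\RR^N$ is described by the rescaled MCF $\Sigma_t=\e^{t/2}M_{-\e^{-t}}$. This moves with velocity $\phi=\mathbf H+\frac12x^\perp$ and is the downward gradient flow of the Gaussian area
\begin{align}
F(\Sigma)=\mu_\Sigma(\RR^N)\,,\qquad \mu_\Sigma=(4\pi)^{-n/2}\,\e^{-|x|^2/4}\,\|\Sigma\|\,,
\end{align}
where $\|\Sigma\|$ is the area measure. The critical points are the shrinkers. The most important ones are the round cylinders $\cC=\SS^k_{\sqrt{2k}}\times\RR^{n-k}$ with $0<k<n$.

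Colding and Minicozzi proved that cylindrical blow ups are unique, \cite{CM1,CM2}, and made this effective in \cite{CM3}. Write $\dist_R(\Sigma,\Gamma)$ for the $C^{2,\beta}$ norm of $B_R\cap\Sigma$ as a graph over $\Gamma$. They consider a smooth rescaled MCF of hypersurfaces with bounded entropy. If it is a small graph over $\cC$ in a large ball for $t\in[t_1,t_1+2]$, and $F$ is close to $F(\cC)$ at $t_1$ and $t_2$, they show that
\begin{align}\label{e:CM}
\dist_R(\Sigma_t,\Sigma_{t_1+1})\le c\,|F(\Sigma_{t_1})-F(\cC)|^\alpha+c\,|F(\Sigma_{t_2})-F(\cC)|^\alpha
\end{align}
for all $t\in[t_1+1,t_2]$. The exponent $\alpha>0$ produced by their proof is less than $1/9$.

We will find the sharp form of this estimate. Closeness to the cylinder will be needed only at one time, and only in the following weak sense.

\begin{Def}
$\dd(\Sigma,\Gamma)$ is the supremum of $\int g\,d\mu_\Sigma-\int g\,d\mu_\Gamma$ over $C^1$ functions $g$ with $|g|\le1$ and $|\nabla g|\le1$.
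\end{Def}

Thus, $\dd(\Sigma_i,\cC)\to0$ means that the area measures converge weakly and $F(\Sigma_i)\to F(\cC)$. We write $\|\phi\|$ for the $L^2(\mu_\Sigma)$ norm of $\phi$ and $[s]^\alpha=|s|^\alpha\operatorname{sign}s$. Set
\begin{align}
c_\star=\bigl(9\,k\,(n-k)\,F(\cC)\bigr)^{1/6}\,.
\end{align}

\begin{Thm}\label{t:main}
Let $\cC\subset\RR^N$ be a round cylinder. Given $c>c_\star$ and $R>2n$, there exist $\epsilon,C>0$ with the following property. If $\Sigma_t$ is a rescaled integral Brakke flow on $[t_1,t_2]$ with
\begin{align}\label{e:hyp}
\dd(\Sigma_{t_1},\cC)<\epsilon\quad\text{and}\quad F(\Sigma_{t_2})>F(\cC)-\epsilon\,,
\end{align}
then:
\begin{enumerate}
\item $\int_{t_1}^{t_2}\|\phi\|\,dt\le c\,[F(\Sigma_{t_1})-F(\cC)]^{1/3}-c\,[F(\Sigma_{t_2})-F(\cC)]^{1/3}$.
\item $\dd(\Sigma_t,\Sigma_{t_1})\le C\,(F(\Sigma_{t_1})-F(\Sigma_{t_2}))^{1/3}$ for $t\in[t_1,t_2]$.
\item If the flow is smooth, then $\dist_R(\Sigma_t,\Sigma_{t_1+1})\le C\,(F(\Sigma_{t_1})-F(\Sigma_{t_2}))^{1/3}$ for $t\in[t_1+1,t_2]$.
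\end{enumerate}
For all $k$, $n$ and $N$, each of these fails for exponents above $1/3$, and (1) fails for $c<c_\star$.
\end{Thm}

The hypotheses in \cite{CM3}, with suitable constants, imply \eqr{e:hyp}. So the best exponent in \eqr{e:CM} is $1/3$. Moreover, the bound in (3) involves only the drop in $F$, which can be much smaller than $|F-F(\cC)|$.

The flow plays almost no role in the proof. The work goes into the next theorem, which is about a single varifold. We set $\|\phi\|=\infty$ unless the first variation is given by a locally square integrable mean curvature.

\begin{Thm}\label{t:loj}
Let $\cC\subset\RR^N$ be a round cylinder. Given $c>c_\star$, there exists $\epsilon_0>0$ so that every integral $n$-varifold $\Sigma$ with $\dd(\Sigma,\cC)<\epsilon_0$ satisfies
\begin{align}\label{e:loj}
|F(\Sigma)-F(\cC)|^{2/3}\le\frac c3\,\|\phi\|\,.
\end{align}
This fails for $c<c_\star$.
\end{Thm}

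The closest earlier inequality is due to Zhu, \cite{Z}, who improved the exponent in \cite{CM1,CM2}. For smooth $\Sigma$ with bounded entropy that are small graphs in a large ball $B_R$, with curvature bounds there, he showed that
\begin{align}
|F(\Sigma)-F(\cC)|\le C\,\|\phi\|^{3/2}+C\,R^{3n/4}\,\e^{-3(R-5)^2/16}\,.\notag
\end{align}
The power of $\|\phi\|$ is the same as in \eqr{e:loj}. However, the last term has to be controlled along the flow by repeatedly enlarging $R$, as in \cite{CIM,CM1}. Theorem \ref{t:loj} removes that term, together with the assumptions on regularity and entropy.

Other proofs of uniqueness were given by Ghosh, \cite{G}, and Bamler--Lai, \cite{BL}. The latter includes the stability of necks in any codimension and asymptotic expansions to high order; see also \cite{FL}. For closed shrinkers, asymptotically conical shrinkers, and first singularities of surfaces in $\RR^3$, see \cite{Sc}, \cite{CS} and \cite{O}, respectively.

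\vskip1mm
Our argument allows other cross-sections. Let $S$ be a closed embedded $k$-dimensional shrinker, with position vector $z$ and Jacobi operator
\begin{align}
L_S=\Delta^\perp-\tfrac12\nabla^\perp_{z^T}+\tfrac12+\langle\,\cdot\,,A_{ij}\rangle A_{ij}\,.\notag
\end{align}
By \cite{S1,Sc}, there is $\alpha_S\in(0,1/2]$ so that all graphs $S'$ over $S$ with small $C^{2,\beta}$ norm satisfy
\begin{align}\label{e:LS}
|F(S')-F(S)|^{1-\alpha_S}\le C\,\|\phi_{S'}\|\,.
\end{align}
Set $E_j=\ker(L_S-j/2)$. The translations $\partial_{z_l}^\perp$ lie in $E_1$, and $z^\perp$ lies in $E_2$. For $j\ge1$, define a quadratic form by
\begin{align}
Q_j(\psi)=\int_S\bigl(|z|^2-2k+4j-4\bigr)\,|\psi|^2\,d\mu_S\,.
\end{align}
Its domain is $E_j$ when $j\ge2$, and the orthogonal complement of the translations in $E_1$ when $j=1$. We call $S$ \emph{definite} if the $Q_j$ are all positive definite or all negative definite.

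\begin{Thm}\label{t:gen}
Suppose that $S$ is definite, $\cC=S\times\RR^{n-k}$ and $\alpha=\min\{1/3,\alpha_S\}$. There exist $c,\epsilon_0>0$ so that every integral $n$-varifold with $\dd(\Sigma,\cC)<\epsilon_0$ satisfies
\begin{align}\label{e:gen}
|F(\Sigma)-F(\cC)|^{1-\alpha}\le\alpha\,c\,\|\phi\|\,.
\end{align}
Furthermore, (1)--(3) in Theorem \ref{t:main} hold for this $\cC$ and $c$, with $\alpha$ in place of $1/3$.
\end{Thm}

When $k=2$, the forms with $j\ge2$ are automatically positive. Hence, a closed embedded shrinking surface is definite as soon as $E_1$ consists of translations. Zhu, \cite{Z}, treated products where every $E_j$, including the space $E_0$ of Jacobi fields, comes from symmetries and a certain integral is nonzero. Here nothing is assumed about $E_0$. Not every $S$ is definite (the Clifford torus is not), and we do not know whether the hypothesis can be dropped.

\section{The model case}

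Two elementary facts explain the exponent and the constant. The first is Lojasiewicz's length estimate. Using signed powers, there is no need to treat the times above and below the critical value separately.

\begin{Lem}\label{l:calc}
Let $0<\alpha<1$. Suppose that $f$ and $\delta\ge0$ are functions on $[t_1,t_2]$ with $\int_t^{t'}\delta^2\le f(t)-f(t')$ for all $t\le t'$. If $|f|^{1-\alpha}\le\alpha\,c\,\delta$ almost everywhere, then
\begin{align}
\int_{t_1}^{t_2}\delta\le c\,[f(t_1)]^\alpha-c\,[f(t_2)]^\alpha\le2c\,(f(t_1)-f(t_2))^\alpha\,.
\end{align}
\end{Lem}

\begin{proof}
Both $f$ and $[f]^\alpha$ are non-increasing, and $\delta^2\le-f'$ almost everywhere. At almost every time where $f\ne0$, this gives
\begin{align}
-c\,([f]^\alpha)'\ge\alpha\,c\,|f|^{\alpha-1}\,\delta^2\ge\delta\,.\notag
\end{align}
The set $\{f=0\}$ is an interval, on which $\delta=0$ almost everywhere. Now integrate, noting that the singular part of the derivative has the favorable sign. The second inequality is the H\"older continuity of $[s]^\alpha$.
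\end{proof}

The second fact concerns a cubic polynomial. Let $\cC$ be a round cylinder and $m=n-k$. On symmetric $m\times m$ matrices $B$, define a norm and a function by
\begin{align}\label{e:cubic}
\|B\|^2=8\,F(\cC)\,\tr B^2\,,\qquad F_3(B)=\frac{32\,F(\cC)}{3\sqrt{2k}}\,\tr B^3\,.
\end{align}
We will see that $F_3$ is the leading term of $F-F(\cC)$ along the Jacobi fields. Its gradient is $\nabla F_3=4B^2/\sqrt{2k}$, so $\|\nabla F_3\|^2=64\,F(\cC)\,k^{-1}\tr B^4$. H\"older's inequality $|\tr B^3|\le m^{1/4}(\tr B^4)^{3/4}$ now reads
\begin{align}\label{e:model}
|F_3|^{2/3}\le\frac{c_\star}3\,\|\nabla F_3\|\,.
\end{align}

\section{Varifolds near a cylinder}\label{s:var}

In this section, we compare a varifold with a smooth submanifold that is almost a shrinker. The point is that everything can be estimated from one fixed ball.

From now on, $\cC=S\times\RR^m$, with coordinates $x=(z,y)$. The graph of a normal field $u$ is $\cC_u$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We consider two sequences:
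\begin{enumerate}
\item[(A)] Integral varifolds $\Sigma_i$ with $\dd(\Sigma_i,\cC)\to0$ and $\delta_i=\|\phi_{\Sigma_i}\|\to0$.
\item[(B)] Smooth submanifolds $\Gamma_i=\cO_i(\cC_{u_i})$, where the rotations $\cO_i$ converge to the identity and $\|u_i\|_{C^4}+\sup|y|\,|\nabla_yu_i|\to0$. We assume that there are a fixed $q$ and numbers $\sigma_i\to0$ with
\[
|\phi_{\Gamma_i}|+|\nabla^\perp\phi_{\Gamma_i}|\le C\,\sigma_i\,\langle x\rangle^q\,.
\]
\end{enumerate}
We drop the index and write $\mu=\mu_\Sigma$ and $\phi=\phi_\Sigma$. All statements are for large $i$. Constants $C$ are independent of $i$, while constants $C_0$ depend only on $\cC$.

On $\Gamma$, the quantities $|A|$, $|\nabla A|$ and $|x^\perp|$ are at most $C_0$. Fix a small $r\in(0,1/2)$, depending only on $\cC$. Each $x$ within $2r$ of $\Gamma$ is then uniquely $p+\xi$, where $p=\pi(x)$ is the closest point in $\Gamma$. Let $\cU=\{|\xi|<r\}$. Let $D=D_\Gamma$ be a fixed smooth non-decreasing function of the distance to $\Gamma$ that equals $|\xi|^2/2$ on $\cU$ and is constant beyond distance $3r/2$. Let $\zeta$ be a cutoff function of $|\xi|$ that is supported in $\cU$ and is one where $|\xi|\le r/2$.

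Write $T$ and $P$ for the orthogonal projections to $T_x\Sigma$ and $T_p\Gamma$. Set $\tau=|T-P|$ on $\cU$ and $\tau=0$ elsewhere. The \emph{excess} $\cE$ is defined by
\begin{align}
\eta=D+\tau^2\,,\qquad\cE=\int\eta\,d\mu+\delta^2\,.
\end{align}

\begin{Pro}\label{p:var}
There exists $R_0$, depending only on $\cC$, so that (A) and (B) imply
\begin{align}
\cE&\le C\Bigl(\int_{B_{R_0}}D\,d\mu+\delta^2+\sigma^2\Bigr)\,,\label{e:var1}\\
|F(\Sigma)-F(\Gamma)|&\le C\,(\cE+\sigma^2)\,.\label{e:var2}
\end{align}
\end{Pro}

The main tool is the first variation formula. With $\Div X=\tr(T\,\nabla X)-\frac12\langle x,X\rangle$, it says that
\begin{align}\label{e:fv}
\int\Div X\,d\mu=-\int\langle\phi,X\rangle\,d\mu
\end{align}
for compactly supported $C^1$ vector fields. Since $F$ and $\delta$ are finite, a cutoff extends this to all $C^1$ fields where $X$, $\nabla X$ and $\langle x,X\rangle$ are bounded.

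\subsection{The excess does not concentrate at infinity}

We will combine Allard's tilt estimate, \cite{A}, with a varifold version of the Gaussian Poincar\'e inequality in \cite{CM1}.\footnote{For flows, estimates that rule out concentration at infinity appear in \cite{ADS,SWX,G}.}

\begin{Lem}\label{l:poin}
If $g\ge0$ is a bounded $C^1$ function and $|T\nabla g|^2\le g\,\gamma$ for a function $\gamma\ge0$, then
\begin{align}
\int|x|^2\,g\,d\mu\le C_0\int\bigl(g+\gamma+g\,|\phi|^2\bigr)\,d\mu\,.
\end{align}
\end{Lem}

\begin{proof}
Let $0\le\chi\le1$ have compact support and $|\nabla\chi|\le1$. Taking $X=\chi^2g\,x$ in \eqr{e:fv} gives
\begin{align}
\frac12\int\chi^2g\,|x|^2\,d\mu\le n\int g\,d\mu+\int\chi\sqrt g\,|x|\,\bigl(2\sqrt g+\sqrt\gamma+\sqrt g\,|\phi|\bigr)\,d\mu\,.\notag
\end{align}
Absorb the factor $\chi\sqrt g\,|x|$ on the left and let $\chi$ increase to one.
\end{proof}

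\begin{proof}[Proof of \eqr{e:var1}]
Set $\omega=\sigma^2\langle x\rangle^{2q}/(1+\sigma^2\langle x\rangle^{2q})$. In addition to (B), we have $|\phi_\Gamma|\le C$ and $|\nabla^\perp\phi_\Gamma|\le C\langle x\rangle$. Hence, on $\cU$,
\begin{align}\label{e:om1}
|\phi_\Gamma(p)|^2+\langle p\rangle^{-2}\,|\nabla^\perp\phi_\Gamma(p)|^2\le C\,\omega(x)\,.
\end{align}
Since $\omega\le1$ and $|\nabla\omega|\le C\omega$, Lemma \ref{l:poin} gives $\int|x|^2\omega\,d\mu\le C\int\omega\,d\mu+C\delta^2$. The part of the last integral outside of a fixed ball can be absorbed, and $\omega\le C\sigma^2$ in that ball. Therefore,
\begin{align}\label{e:om2}
\int\omega\,d\mu\le C\,(\sigma^2+\delta^2)\,.
\end{align}

Let $A^\xi$ be the shape operator of $\Gamma$ in the direction $\xi$. On $\cU$, we have $\nabla D=\xi$ and $d\pi=(I-A^\xi)^{-1}P$, so
\[
\nabla\xi=P^\perp-A^\xi P+O(|\xi|^2)\,.
\]
Since $\tr(TP^\perp)=\tau^2/2$ and $|PTP-P|\le\tau^2/2$, it follows that
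\begin{align}
\Div\nabla D=\tfrac12\tau^2-\langle\phi_\Gamma(p),\xi\rangle+O(|\xi|\,\tau^2+|\xi|^2)\,.\notag
\end{align}
Outside of $\cU$, we have $D\ge r^2/2$. We also have $|\Div\nabla D|\le C_0$ there, because $\langle x,\xi\rangle=\langle p^\perp,\xi\rangle+|\xi|^2$ is bounded. Thus, everywhere,
\[
\Div\nabla D\ge\tfrac14\eta-C_0\,D-C\,\omega\,.
\]
Using \eqr{e:fv}, \eqr{e:om2} and $|\nabla D|^2\le C_0D$, we get
\begin{align}\label{e:cacc}
\int\eta\,d\mu\le C_0\int D\,d\mu+C\,(\delta^2+\sigma^2)\,.
\end{align}
Next, $|T\xi|\le\tau|\xi|$ on $\cU$, so $|T\nabla D|^2\le C_0D\eta$ everywhere. Lemma \ref{l:poin} and \eqr{e:cacc} give
\[
\int|x|^2D\,d\mu\le C_0\int D\,d\mu+C\,(\delta^2+\sigma^2)\,.
\]
If $R_0^2\ge2C_0$, then the integral over the complement of $B_{R_0}$ is absorbed on the left. This bounds $\int D\,d\mu$ by the right side of \eqr{e:var1}, and \eqr{e:cacc} finishes the proof.
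\end{proof}

In particular, $\cE\to0$. We increase $R_0$, if needed, so that $S\times B_1\subset B_{R_0}$.

\subsection{Lipschitz approximation}

The next lemma is a variant of the approximations in \cite{A,B}. We include the proof since we need the curvature of $\Gamma$ to contribute nothing to the error.

\begin{Lem}\label{l:lip}
Fix $R$. There is a normal field $v$ on $\Gamma\cap B_{R+1}$, with Lipschitz constant at most $C$ and $\sup|v|=o(1)$, so that:
\begin{enumerate}
\item In $B_R$, the varifold $\Sigma$ and the graph $\Sigma'$ of $v$ differ by mass at most $C\cE$.
\item $\|v\|^2_{W^{1,2}}\le C\cE$.
\item Except for a set of $\|\Sigma\|$-measure at most $C\delta^2$, all points of $B_R$ are within $o(1)$ of $\cC$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\gamma>0$ be a small constant, chosen below. Call $x\in\overline{B_{R+2}}$ \emph{tame} if $\Sigma$ has density at least one at $x$ and
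\[
\int_{B_s(x)}|\phi|^2\,d\|\Sigma\|\le\|\Sigma\|(B_s(x))\quad\text{for all }s<1\,.
\]
Call a tame point \emph{good} if, in addition, $\int_{B_s(x)}\eta\,d\|\Sigma\|\le\gamma\,\|\Sigma\|(B_s(x))$ for all $s<1$. By the Besicovitch covering theorem, the points of $\overline{B_{R+2}}$ that are not tame have measure at most $C\delta^2$. Those that are not good have measure at most $C\gamma^{-1}\cE$.

Let $\Theta(x,s)$ be the density ratio of $\Sigma$ in $B_s(x)$. At a tame point, the averages of $|\mathbf H|$ are at most a constant $\Lambda$. So $\e^{\Lambda s}\Theta(x,s)$ is non-decreasing in $s$ by the monotonicity formula, \cite[\S17]{S2}. In particular,
\begin{align}\label{e:low}
\Theta(x,s)\ge\e^{-\Lambda s}\,.
\end{align}
This inequality and the two integral conditions pass to limits in $x$, so the sets of tame and good points are compact. By \eqr{e:low} and (A), tame points are within $o(1)$ of $\cC$, which gives (3).

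Comparing with a fixed small radius and using (A) again, we see that $\Theta(x_i,s_i)\to1$ whenever $x_i$ is tame for $\Sigma_i$ and $s_i\to0$. The density at tame points is therefore in $[1,2)$. Since $\Sigma$ is integral, $\|\Sigma\|$ agrees with Hausdorff measure on the tame set.

We claim that there are $\gamma,s_0>0$ so that, for large $i$, every good $x$ and every $s\le s_0$:
\begin{enumerate}
\item[(a)] If $x'$ is tame and $|x'-x|=s$, then $|\pi(x')-\pi(x)|\ge s/2$.
\item[(b)] If $p'\in\Gamma$ and $|p'-\pi(x)|=s$, then $B_{3s}(x)\cap\pi^{-1}(B_s(p'))$ has at least half the mass of a flat $n$-disk of radius $s$.
\end{enumerate}
If not, there are counterexamples with $\gamma\to0$, $s\to0$ and $i\to\infty$. Along a subsequence, $s^{-1}(\Sigma-x)$ converges to a stationary varifold whose density ratios about the origin all equal one. Since $\gamma\to0$, its tangent planes all equal $P_\infty=\lim T_{\pi(x)}\Gamma$. By the equality case of the monotonicity formula, it is supported in $P_\infty$. By the constancy theorem, it is $P_\infty$ with multiplicity one.

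The maps $s^{-1}(\pi(x+s\,\cdot)-\pi(x))$ converge to the projection onto $P_\infty$. The points $s^{-1}(p'-\pi(x))$ subconverge to a unit vector in $P_\infty$. So do the points $s^{-1}(x'-x)$, by \eqr{e:low}. Hence, (a) and (b) eventually hold, and the claim follows.

By (a) and the fact that $|\xi|=o(1)$ at tame points, any two good points satisfy $|\pi(x')-\pi(x)|\ge|x'-x|/2$. Thus, the good set is the graph of a Lipschitz normal field over a compact set $Z\subset\Gamma$. Extend this as an $\RR^N$-valued Lipschitz map with the same supremum, and let $v$ be the normal part of the extension.

It remains to bound the size of the holes. The good points carry all but $o(1)$ of the mass in $B_{R+2}$. So each $p'\in(\Gamma\cap B_{R+1})\setminus Z$ has distance $s(p')=o(1)$ from $Z$. By (b), there is mass at least $s(p')^n/C$ in $B_{R+2}$ that projects into $B_{s(p')}(p')$, and none of it is good. The Vitali covering lemma now shows that $(\Gamma\cap B_{R+1})\setminus Z$ has area at most $C\cE$. This proves (1). It also proves (2), since $|v|^2+|\nabla v|^2\le C\,\eta(p+v(p))$ for almost every $p\in Z$.
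\end{proof}

\subsection{Comparing Gaussian areas}

Far from the origin, $\Sigma$ need not be a graph. We get around this with a vector field that converts the area there into an integral over a fixed ball.

\begin{proof}[Proof of \eqr{e:var2}]
Parameterize $\Gamma$ by $\cC$. Since $u$ is perpendicular to $\RR^m$, the measure $\mu_\Gamma$ becomes $W(z,y)\,\e^{-|y|^2/4}\,dz\,dy$, where $W$, $1/W$ and $\nabla W$ are bounded. For $y\ne0$, define
\begin{align}
Y_0=-\frac{y}{W(z,y)}\int_1^\infty W(z,sy)\,s^{m-1}\,\e^{-(s^2-1)|y|^2/4}\,ds\,.
\end{align}
With $w=W\e^{-|y|^2/4}$, we have
\[
\operatorname{div}_y(w\,Y_0)=-\int_1^\infty\partial_s\bigl(s^mw(z,sy)\bigr)\,ds=w\,.
\]
Moreover, $|Y_0|+|\nabla Y_0|\le C/|y|$ for $|y|\ge1$. Multiply $Y_0$ by a function of $y$ that is zero for $|y|\le1$ and one for $|y|\ge2$, and push it forward to $\Gamma$. The result is a tangent field $Y$ with
\begin{align}\label{e:Y}
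|Y|+|\nabla Y|\le C\,\langle p\rangle^{-1}\,,\qquad\operatorname{div}_\Gamma Y-\tfrac12\langle p,Y\rangle=1-\chi\,,
\end{align}
where $\chi$ is bounded and supported in a fixed ball. By the divergence theorem, $F(\Gamma)=\int\chi\,d\mu_\Gamma$.

Extend $Y$ to $\cU$ by $X(p+\xi)=(I-A^\xi)\,Y(p)$. If $\nu$ is normal to $\Gamma$ at $p$, then $\nabla_\nu X=-A^\nu Y$. If $V$ is tangent, move $p$ with velocity $V$ and keep $\xi$ parallel in the normal bundle. Then $x$ has velocity $(I-A^\xi)V$, and the Codazzi equation gives
\[
\nabla_{(I-A^\xi)V}X=(I-A^\xi)\nabla^\Gamma_VY-(\nabla_YA)^\xi V+A\bigl(V,(I-A^\xi)Y\bigr)\,.
\]
Consequently,
\begin{align}
\tr(P\,\nabla X)&=\operatorname{div}_\Gamma Y-\langle\nabla^\perp_Y\mathbf H_\Gamma,\xi\rangle+O(|\xi|^2)\,,\notag\\
\langle\nabla_VX,\nu\rangle+\langle\nabla_\nu X,V\rangle&=O(|\xi|\,|V|\,|\nu|)\,.\notag
\end{align}
The matrix $T-P$ is symmetric, and its diagonal blocks with respect to $P$ are $O(\tau^2)$. So the second line gives $\tr((T-P)\nabla X)=O(\eta)$. Finally,
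\[
\langle x,X\rangle=\langle p,Y\rangle-\langle A(Y,p^T),\xi\rangle=\langle p,Y\rangle+\langle\nabla_Y^\perp p^\perp,\xi\rangle\,.
\]
Putting these together,
\begin{align}
\Div X=1-\chi(p)-\langle\nabla_Y^\perp\phi_\Gamma,\xi\rangle+O(\eta)\quad\text{on }\cU\,.
\end{align}
Where $\zeta\ne1$, the function $\eta$ has a positive lower bound. Hence, by \eqr{e:om1} and \eqr{e:Y}, we have everywhere that
\[
\Div(\zeta X)=1-\zeta\,\chi\circ\pi+O(\eta+\omega)\,.
\]
The mean curvature of an integral varifold is normal to it, \cite[5.8]{B}. Since $PX=X$, this gives $|\langle\phi,\zeta X\rangle|\le C\,|\phi|\,\tau$. Now \eqr{e:fv} and \eqr{e:om2} show that
\[
F(\Sigma)=\int\zeta\,\chi\circ\pi\,d\mu+O(\cE+\sigma^2)\,.
\]
The integrand is supported in a fixed ball. By Lemma \ref{l:lip}, we may replace $\Sigma$ by $\Sigma'$ at the cost of $O(\cE)$. On $\Sigma'$, we have $\zeta=1$ and the Gaussian area element is
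\[
\bigl(1-\langle\phi_\Gamma,v\rangle+O(|v|^2+|\nabla v|^2)\bigr)\,d\mu_\Gamma\,.
\]
The integral is therefore $\int\chi\,d\mu_\Gamma+O(\cE+\sigma^2)$, as required.
\end{proof}

\section{A Lojasiewicz inequality without error terms}

We next build a finite dimensional family of approximate shrinkers and show that the one closest to $\Sigma$ has excess $O(\|\phi\|^2)$.\footnote{Comparing with approximate solutions built from non-integrable Jacobi fields goes back to Sz\'ekelyhidi, \cite{Sz}, and is used for MCF in \cite{G}. A second order obstruction is the basis of \cite{Z}. For Ricci flow on products with an Einstein factor, Li, \cite{Li}, building on work with Fang, uses a family like \eqr{e:u} and a single radial obstruction for all resonant modes. Lemmas \ref{l:fam} and \ref{l:obs} are counterparts of these for MCF.} Throughout this section, $S$ is definite. Norms and inner products of normal fields on $\cC$ are taken in $L^2(\mu_\cC)$.

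\subsection{Approximate shrinkers}

Define the Euler--Lagrange operator $\cM$ by
\[
\frac d{ds}\Big|_{s=0}F(\cC_{u+s\psi})=-\langle\cM(u),\psi\rangle\,.
\]
It is a smooth function of $z$, $u$, $\nabla u$, $\nabla^2u$ and $y\cdot\nabla_yu$. The fields $\cM(u)$ and $\phi_{\cC_u}$ are related by a linear isomorphism that depends smoothly on $(z,u,\nabla u)$ and is the identity at $u=0$.

The linearization of $\cM$ at zero is $L=L_S+\cL_y$, where $\cL_y=\Delta_y-\frac12y\cdot\nabla_y$. On the space $\cH_j$ of Hermite polynomials of degree $j$, we have $\cL_y=-j/2$. So $L$ has an orthonormal basis of eigenfields that are polynomial in $y$, and its kernel is the finite sum
\begin{align}
\cK=\bigoplus_{j=0}^J\cH_j\otimes E_j=\cK_{\mathrm{rot}}\oplus\cK_0\oplus\cK_+\,.
\end{align}
Here $\cK_{\mathrm{rot}}$ consists of the normal parts of rotation fields; it is spanned by the rotations of $S$ and the fields $y_l\,\partial_{z_{l'}}^\perp$. Its orthogonal complement splits into $\cK_0\subset E_0$ and the part $\cK_+$ with $j\ge1$. Let $\Pi$ be the orthogonal projection to $\cK$.

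For small $b\in E_0$, the implicit function theorem on $S$ gives a normal field $w_b=b+O(\|b\|^2)$, independent of $y$ and smooth in $b$, with $\cM(w_b)\in E_0$.

The area element of $\cC_u$ is that of its slice $\{y=\text{const}\}$ times
\[
1+\tfrac12\sum_l|(\partial_{y_l}u)^\perp|^2+O(|\nabla_yu|^4)\,,
\]
where $\perp$ refers to the slice. It follows that the linearization of $\cM$ at $w_b$ has the form $L_b=L_{S,b}+G_b\,\cL_y$. Here $L_{S,b}$ is an elliptic operator on $S$ and $G_b$ is an endomorphism of the normal bundle of $S$. Both are smooth in $b$, with $L_{S,0}=L_S$ and $G_0=I$.

The operator $L_S-j/2$ is invertible on $E_j^\perp$. Hence, for $1\le j\le J$, $\psi\in E_j$ and $b$ small, there is a unique $\psi_b\in\psi+E_j^\perp$ with $(L_{S,b}-\frac j2G_b)\psi_b\in E_j$. Applying this to the coefficients of $a\in\cK_+$ gives a field $a_b$, linear in $a$ and smooth in $b$, with $a_0=a$ and
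\begin{align}\label{e:kappa}
\kappa:=\cM(w_b)+L_b\,a_b\in\cK\,.
\end{align}
The two terms in $\kappa$ are orthogonal, since the second involves only $j\ge1$.

Fix a cutoff function $\chi_0$ on $\RR^m$ that is one on $B_1$ and supported in $B_2$. Set
\begin{align}\label{e:u}
u=u_{a,b}=w_b+\chi_0\bigl(\|a\|^{\frac1{2J+2}}\,y\bigr)\,a_b\,,\qquad\sigma=\|a\|^2+\|\kappa\|\,.
\end{align}

\begin{Lem}\label{l:fam}
If $(a,b)\to0$, then $\cC_u$ satisfies (B) with this $\sigma$. Moreover, for a fixed $q$,
\begin{align}
|\cM(u)-\kappa|+|\nabla(\cM(u)-\kappa)|&\le C\,\|a\|^2\,\langle y\rangle^q\,,\label{e:M}\\
|F(\cC_u)-F(\cC)|^{1-\alpha}&\le C\,\sigma\,,\label{e:Fu}
\end{align}
where $\alpha=\min\{1/3,\alpha_S\}$.
\end{Lem}

\begin{proof}
The field $u-w_b$ and its first four derivatives are at most $C\|a\|\langle y\rangle^J$. On their support, $\|a\|\langle y\rangle^{J+1}\le C\|a\|^{1/2}$. This gives the smallness of $u$ required in (B).

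Where the cutoff is one, \eqr{e:M} is Taylor's theorem at $w_b$. Elsewhere, $\|a\|^2|y|^{4J+4}\ge1$ and the left side of \eqr{e:M} is bounded by a fixed polynomial. So \eqr{e:M} holds for $q$ large, and the rest of (B) follows.

Next, expand the integrand of $F$ to second order at $w_b$. The remainder integrates to $O(\|a\|^3)$. Removing the cutoff from the other terms produces Gaussian tails, which are also $O(\|a\|^3)$. Thus,
\[
F(\cC_u)=F(\cC_{w_b})-\langle\cM(w_b),a_b\rangle-\tfrac12\langle L_ba_b,a_b\rangle+O(\|a\|^3)=F(\cC_{w_b})+O(\sigma^{3/2})\,.
\]
Finally, \eqr{e:LS} gives $|F(\cC_{w_b})-F(\cC)|^{1-\alpha_S}\le C\|\cM(w_b)\|\le C\sigma$.
\end{proof}

\subsection{The obstruction}

The next lemma shows that the fields in $\cK_+$ cannot be integrated to shrinkers. It comes from an exact identity, so the second derivative of $\cM$ never has to be computed.

\begin{Lem}\label{l:obs}
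If $(a,b)$ is small, then $\sigma\le C\,\|\Pi\cM(u)\|$.
\end{Lem}

\begin{proof}
Set $\rho_1=|x|^2-2n$ and $\rho_2=|y|^2-2m$. On any $n$-dimensional submanifold,
\[
\Div\nabla\rho_1=-\rho_1\,,\qquad\Div\nabla\rho_2=-\rho_2-2\sum_l|\partial_{y_l}^\perp|^2\,.
\]
On $\cC_u$, formula \eqr{e:fv} holds for polynomial vector fields. Taking $X=\rho_2\nabla\rho_1-\rho_1\nabla\rho_2$ gives
\begin{align}\label{e:id}
\int\rho_1\sum_l|\partial_{y_l}^\perp|^2\,d\mu_{\cC_u}=\int\langle\phi_{\cC_u},\,\rho_1\,y-\rho_2\,x\rangle\,d\mu_{\cC_u}\,.
\end{align}
We evaluate both sides as $(a,b)\to0$, using dominated convergence.

Since $\partial_{y_l}+\partial_{y_l}u$ is tangent to $\cC_u$, the left side is $Q(a)+o(\|a\|^2)$, where
\[
Q(a)=\int\rho_1\,|\nabla_ya|^2\,d\mu_\cC\,.
\]
By (B), the right side is $-\langle\cM(u),\rho_2\,z^\perp\rangle+o(\sigma)$. Because $\rho_2\,z^\perp\in\cH_2\otimes E_2\subset\cK$, we conclude that
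\begin{align}\label{e:Qa}
|Q(a)|\le C\,\|\Pi\cM(u)\|+o(\sigma)\,.
\end{align}

Write $a=\sum h_{j\ell}\,\psi_{j\ell}$, where the $h_{j\ell}$ form an orthonormal basis of $\cH_j$ and $\psi_{j\ell}$ is in the domain of $Q_j$. Split $\rho_1$ as $(|z|^2-2k)+\rho_2$. Terms with different $j$ do not interact in $Q(a)$. For the first summand, this is because the spaces $\cH_{j-1}$ are mutually orthogonal; for the second, because the $E_j$ are. If $h\in\cH_{j-1}$, then $\cL_y\rho_2=-\rho_2$ and Gaussian integration by parts give
\[
\int\rho_2\,h^2=4\int h\;y\cdot\nabla h=4(j-1)\int h^2\,.
\]
It follows that $Q(a)=\sum\frac j2\,Q_j(\psi_{j\ell})$. Since $S$ is definite, $\|a\|^2\le C\,|Q(a)|$. Also, $\|\kappa\|\le\|\Pi\cM(u)\|+C\|a\|^2$ by \eqr{e:M}. Combining these with \eqr{e:Qa} gives $\sigma\le C\|\Pi\cM(u)\|+o(\sigma)$.
\end{proof}

\subsection{The closest approximate shrinker}

For $\theta\in\cK_{\mathrm{rot}}$, choose a skew matrix $\hat\theta$, linear in $\theta$, with $(\hat\theta x)^\perp=\theta$. Given a small $\lambda=\theta+b+a\in\cK_{\mathrm{rot}}\oplus\cK_0\oplus\cK_+$, set
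\[
\Gamma_\lambda=\exp(\hat\theta)\,\bigl(\cC_{u_{a,b}}\bigr)\,.
\]
The cutoff in \eqr{e:u} is one on $B_{R_0+2}$. In this ball, $\Gamma_\lambda$ therefore depends smoothly on $\lambda$ and is the graph over $\cC$ of $\lambda+O(\|\lambda\|^2)$. No nonzero element of $\cK$ vanishes on $S\times B_1$. So we can fix a small closed ball about $0\in\cK$ in which $\cC\cap B_{R_0}\subset\Gamma_\lambda$ only for $\lambda=0$.

Suppose that $\Sigma_i$ satisfies (A), and let $\lambda_i$ minimize $\int_{B_{R_0}}D_{\Gamma_\lambda}\,d\mu_{\Sigma_i}$ over this ball. The minimum tends to zero, so $\lambda_i\to0$. By Lemma \ref{l:fam}, Section \ref{s:var} applies to $\Gamma_i=\Gamma_{\lambda_i}$.

\begin{Pro}\label{p:best}
For this choice of $\Gamma_i$ and large $i$,
\begin{align}
\cE_i+\sigma_i^2\le C\,\delta_i^2\qquad\text{and}\qquad\|\Pi\cM(u_i)\|\le(1+o(1))\,\delta_i\,.
\end{align}
\end{Pro}

\begin{proof}
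Set $\epsilon_i^2=\cE_i+\sigma_i^2$, so that $\delta_i\le\epsilon_i\to0$. We may assume that $\epsilon_i>0$. Identify normal fields on $\Gamma_i$ and on $\cC$ using the parameterization and normal projection, and let $v_i$ be given by Lemma \ref{l:lip}. Every subsequence has a further subsequence along which:
\begin{itemize}
\item $\delta_i/\epsilon_i\to\bar\delta$.
\item $\cM(u_i)/\epsilon_i\to\varphi$ in $L^2$. This uses \eqr{e:M} and the Arzel\`a--Ascoli theorem.
\item $v_i/\epsilon_i\to v$ weakly in $W^{1,2}$ and strongly in $L^2$ on each ball.
\end{itemize}
The fields $v_i$ depend on the radius $R$ in Lemma \ref{l:lip}. However, those for different radii agree off sets of measure $o(1)$, so $v$ is defined on all of $\cC$. Since $D=o(1)$ on $\Sigma_i'$, we have $\int_{B_R}D\,d\mu_{\Sigma_i'}\le(1+o(1))\,\cE_i$ for each $R$. Hence, $v\in L^2(\mu_\cC)$.

\vskip1mm
\noindent{\bf Step 1}: The limiting equation. Let $\psi$ be a smooth normal field with compact support and apply \eqr{e:fv} to $X=\zeta\,\psi\circ\pi$. The right side is at most $\delta_i\,(\|\psi\|+o(1))$ in absolute value. On the left, replacing $\Sigma_i$ by $\Sigma_i'$ costs $O(\epsilon_i^2)$. What remains is the derivative at $s=0$ of the Gaussian area of the graph of $v_i+s\psi$.

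The area integrand is smooth in $(v_i,\nabla v_i)$, and these stay bounded. By Taylor's theorem, the derivative is
\[
-\int\langle\phi_{\Gamma_i},\psi\rangle\,d\mu_{\Gamma_i}+I_i(v_i,\psi)+O(\|v_i\|^2_{W^{1,2}})\,,
\]
where $I_i$ is the second variation of $F$ at $\Gamma_i$. The coefficients of $I_i$ converge locally uniformly to those of the second variation at $\cC$, which is $-\langle\,\cdot\,,L\psi\rangle$. Dividing by $\epsilon_i$ gives
\begin{align}\label{e:lim}
|\langle v,L\psi\rangle+\langle\varphi,\psi\rangle|\le\bar\delta\,\|\psi\|\,.
\end{align}
Since $v$ and $\varphi$ are in $L^2$, a cutoff extends this to all smooth $\psi$ that are polynomial in $y$. Taking $\psi=\Pi\varphi$, we get
\begin{align}\label{e:Pi}
\|\Pi\varphi\|\le\bar\delta\,.
\end{align}

\vskip1mm
\noindent{\bf Step 2}: $\bar\delta>0$. Suppose instead that $\bar\delta=0$. Then \eqr{e:Pi} and Lemma \ref{l:obs} give $\sigma_i=o(\epsilon_i)$, so $\varphi=0$. Testing \eqr{e:lim} with the eigenfields of $L$ shows that $v\in\cK$. Furthermore, \eqr{e:var1} gives
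\begin{align}\label{e:big}
\int_{B_{R_0}}D_{\Gamma_i}\,d\mu_{\Sigma_i}\ge\epsilon_i^2/C\,.
\end{align}
Consider the competitor $\tilde\Gamma_i=\Gamma_{\lambda_i+\epsilon_iv}$. Over $\Gamma_i\cap B_{R_0+1}$, it is the graph of $\epsilon_i\,(v+o(1))$, where the error is uniform. By the strong convergence of $v_i/\epsilon_i$, the integral of $D_{\tilde\Gamma_i}$ over $\Sigma_i'\cap B_{R_0}$ is $o(\epsilon_i^2)$.

The rest of $\Sigma_i\cap B_{R_0}$ has mass $O(\epsilon_i^2)$. By (3) in Lemma \ref{l:lip}, the bounded function $D_{\tilde\Gamma_i}$ is $o(1)$ there, except on a set of mass $C\delta_i^2=o(\epsilon_i^2)$. Therefore,
\[
\int_{B_{R_0}}D_{\tilde\Gamma_i}\,d\mu_{\Sigma_i}=o(\epsilon_i^2)\,.
\]
Together with \eqr{e:big}, this contradicts the choice of $\lambda_i$.

\vskip1mm
Since the original subsequence was arbitrary, Step 2 gives $\epsilon_i\le C\delta_i$. The second claim then follows from \eqr{e:Pi}.
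\end{proof}

\subsection{Proofs of the inequalities}

\begin{proof}[Proof of \eqr{e:gen}]
If no constants work, then there are $\Sigma_i$ with $\dd(\Sigma_i,\cC)\to0$ and $|F(\Sigma_i)-F(\cC)|^{1-\alpha}>i\,\delta_i$. In particular, (A) holds. Proposition \ref{p:best}, \eqr{e:var2} and \eqr{e:Fu} give
\[
|F(\Sigma_i)-F(\cC)|\le C\,\delta_i^2+C\,\delta_i^{1/(1-\alpha)}\le C\,\delta_i^{1/(1-\alpha)}\,,
\]
which is a contradiction for large $i$.
\end{proof}

\begin{proof}[Proof of \eqr{e:loj}]
Let $S=\SS^k_{\sqrt{2k}}$, with outward normal $\nu$ in $\RR^{k+1}$. The operator $L_S$ acts as $\Delta+1$ on multiples of $\nu$, and as $\Delta+\frac12$ in the other normal directions. The eigenvalues of $-\Delta$ are $0,\frac12,\frac{k+1}k,\dots$. Thus, $E_0$ consists of rotations, $E_1$ consists of translations, $E_2=\RR\,\nu$, and the other $E_j$ vanish. Since $Q_2(\nu)>0$, the sphere is definite. Moreover, $b=0$, $\kappa=0$ and
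\[
a=U_B\,\nu\,,\qquad U_B=\langle By,y\rangle-2\tr B\,,
\]
for a symmetric matrix $B$.

If $u=g(y)\,\nu$, then the Gaussian area element of $\cC_u$ is $\Psi(g)\sqrt{1+|\nabla g|^2}\,d\mu_\cC$, where
\[
\Psi(g)=\Bigl(1+\frac g{\sqrt{2k}}\Bigr)^k\,\e^{-\frac{\sqrt{2k}}2g-\frac{g^2}4}=1-\frac{g^2}2+\frac{g^3}{6\sqrt{2k}}+O(g^4)\,.
\]
By symmetry, $\cM(u)$ is a function of $y$ times $\nu$. Up to cubic terms, this function is $\cL_yg+g-g^2/(2\sqrt{2k})$. We have $\cL_yU_B=-U_B$. The $y_l$ are independent Gaussians of variance two, so
\[
\int U_B^2\,d\mu_\cC=8\,F(\cC)\tr B^2\,,\qquad\int U_B^3\,d\mu_\cC=64\,F(\cC)\tr B^3\,.
\]
Polarizing shows that $\Pi(U_B^2\,\nu)=U_{8B^2}\,\nu$. The cutoff in \eqr{e:u} contributes less than any power of $\|B\|$. In the notation of \eqr{e:cubic}, we obtain
\begin{align}\label{e:exp}
F(\cC_u)-F(\cC)=F_3(B)+O(\|B\|^4)\,,\qquad\|\Pi\cM(u)\|=\|\nabla F_3(B)\|+O(\|B\|^3)\,.
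\end{align}

If \eqr{e:loj} fails for some $c>c_\star$ and every $\epsilon_0$, then there is a sequence of counterexamples satisfying (A). Proposition \ref{p:best} gives $\|B_i\|^2\le C\delta_i$. Combined with \eqr{e:var2} and \eqr{e:exp}, it also gives
\[
F(\Sigma_i)-F(\cC)=F_3(B_i)+O(\delta_i^2)\,,\qquad\|\nabla F_3(B_i)\|\le(1+o(1))\,\delta_i\,.
\]
By \eqr{e:model}, we get $3\,|F(\Sigma_i)-F(\cC)|^{2/3}\le(c_\star+o(1))\,\delta_i$, a contradiction.
\end{proof}

\section{Consequences for mean curvature flow}

With a true Lojasiewicz inequality available, the flow can be treated just as in finite dimensions. We do this first, then show that the results are sharp, and end with an application to blow ups.

\subsection{Length controls distance}

Let $\Sigma_t$ be a rescaled integral Brakke flow with $F(\Sigma_{t_1})<\infty$, and set $\mu_t=\mu_{\Sigma_t}$. The slices are integral varifolds for almost every $t$, while $F$ and $\dd$ make sense for every $t$. For $t<t'$ and $C^1$ functions $g\ge0$ with compact support, Brakke's inequality becomes
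\begin{align}\label{e:brakke}
\int g\,d\mu_{t'}-\int g\,d\mu_t\le\int_t^{t'}\!\!\int\bigl(\partial_sg+\langle\nabla g,\phi\rangle-g\,|\phi|^2\bigr)\,d\mu_s\,ds\,.
\end{align}
As in \cite{E}, the function $g=\bigl(1-\e^{t-s}(|x|^2-2n)/\varrho^2\bigr)_+^3$ satisfies $\partial_sg\le\Div\nabla g$. Using \eqr{e:fv} and letting $\varrho\to\infty$ gives Huisken's monotonicity, \cite{H}, without an entropy bound:
\begin{align}\label{e:mono}
\int_t^{t'}\|\phi\|^2\,ds\le F(\Sigma_t)-F(\Sigma_{t'})\,.
\end{align}
A cutoff now extends \eqr{e:brakke} to bounded time-independent $g\ge0$ with bounded gradient. Applying it to $1\pm g$, where $|g|\le1$ and $|\nabla g|\le1$, gives
\begin{align}\label{e:dl}
\dd(\Sigma_t,\Sigma_{t'})\le F(\Sigma_t)-F(\Sigma_{t'})+\sqrt{F(\Sigma_t)}\,\int_t^{t'}\|\phi\|\,ds\,.
\end{align}

\subsection{Effective uniqueness}

\begin{proof}[Proof of (1)--(3) in Theorems \ref{t:main} and \ref{t:gen}]
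In both cases, \eqr{e:gen} holds when $\dd(\Sigma,\cC)<\epsilon_0$; for round cylinders, $\alpha=1/3$ and $c$ is any number above $c_\star$. Set $f(t)=F(\Sigma_t)-F(\cC)$. By \eqr{e:hyp} and \eqr{e:mono}, we have $|f|<\epsilon$ on $[t_1,t_2]$.

Take $\epsilon<\epsilon_0$, and let $t_*$ be the supremum of the times $t\le t_2$ so that $\dd(\Sigma_s,\cC)<\epsilon_0$ for all $s\in[t_1,t]$. By Lemma \ref{l:calc}, the length $\int\|\phi\|$ on $[t_1,t_*]$ is at most $2c\,\epsilon^\alpha$. By \eqr{e:mono} and Cauchy--Schwarz, one more unit of time adds at most $\sqrt{2\epsilon}$. So \eqr{e:dl} gives
\begin{align}\label{e:stay}
\dd(\Sigma_t,\cC)\le C\,\epsilon^\alpha\quad\text{for }t_1\le t\le\min\{t_*+1,t_2\}\,.
\end{align}
For small $\epsilon$, this forces $t_*=t_2$. Lemma \ref{l:calc} now gives (1), and (2) follows from \eqr{e:dl}.

Suppose that the flow is smooth. By White's regularity theorem, \cite{W}, smooth flows that converge as measures to a smooth flow of multiplicity one converge smoothly on compact sets after the initial time. Hence, if $\epsilon$ is small, \eqr{e:stay} implies that $B_{R+3}\cap\Sigma_t$ is the graph over $\cC$ of a field $u(\cdot,t)$ for all $t\in[t_1+\frac14,t_2]$. This field is $C^1$ small and has uniform bounds on each derivative.

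Differentiating the graphical equation in time shows that $\partial_tu$ solves a homogeneous linear parabolic system whose coefficients have uniform bounds. Also, $|\partial_tu|\le C|\phi|$. For $t\ge t_1+1$, interior estimates give
\[
\|\partial_tu(\cdot,t)\|_{C^4(B_{R+1})}\le C\int_{t-\frac12}^t\|\partial_su\|_{L^1(B_{R+2})}\,ds\le C\int_{t-\frac12}^t\|\phi\|\,ds\,.
\]
Integrating in $t$ and using Lemma \ref{l:calc}, we get
\[
\|u(\cdot,t)-u(\cdot,t_1+1)\|_{C^4(B_{R+1})}\le C\,(f(t_1)-f(t_2))^\alpha\,.
\]
Writing one graph over the other gives (3).
\end{proof}

\subsection{Sharpness}

The extremal flow is the $O(m)\times O(k+1)$-symmetric ancient oval in $\RR^{n+1}\subset\RR^N$, \cite{HH}. It is compact and convex, and its rescaled flow converges smoothly on compact sets to the round cylinder $\cC$ as $t\to-\infty$. By \cite{ADS} for $m=1$ and \cite{DH} in general, it is the graph of $g\,\nu$ with
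\begin{align}\label{e:oval}
g(y,t)=-\frac{\sqrt{2k}}{4|t|}\,\bigl(|y|^2-2m\bigr)+o(1/|t|)\,,
\end{align}
uniformly on compact sets.

\begin{proof}[Proof of sharpness in Theorems \ref{t:main} and \ref{t:loj}]
Convexity bounds the area ratios of the oval, so $\dd(\Sigma_t,\cC)\to0$ as $t\to-\infty$. Set $h(t)=F(\cC)-F(\Sigma_t)>0$, so that $h'=\|\phi\|^2$. For each $c>c_\star$, inequality \eqr{e:loj} gives $(h^{-1/3})'\le-3/c^2$ when $t$ is sufficiently negative. Integrating,
\begin{align}\label{e:up}
\limsup_{t\to-\infty}\,|t|\,h(t)^{1/3}\le c_\star^2/3\,.
\end{align}
On the other hand, $\|\phi\|\ge(1-o(1))\,\|\partial_tg\|_{L^2(B_\varrho,\,\mu_\cC)}$ for each fixed $\varrho$. Integrate this in time, use \eqr{e:oval}, and then let $\varrho\to\infty$. This gives
\begin{align}\label{e:down}
\liminf_{t\to-\infty}\,|t|\int_{-\infty}^t\|\phi\|\,ds\ge\frac{\sqrt{2k}}4\,\sqrt{8\,m\,F(\cC)}=c_\star^3/3\,.
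\end{align}
Now take $t_2=t$ very negative and let $t_1\to-\infty$. By \eqr{e:up} and \eqr{e:down}, conclusion (1) requires $c\ge c_\star$. The same then holds for \eqr{e:loj}, since it implies (1) with the same $c$.

Finally, the left sides of (1), (2), (3) and \eqr{e:CM} are at least a positive multiple of $1/|t|$, by \eqr{e:oval} and \eqr{e:down}. With exponent $\alpha$, their right sides are $O(|t|^{-3\alpha})$ by \eqr{e:up}. Hence, $\alpha\le1/3$.
\end{proof}

\subsection{Blow ups with moving centers}

The application in \cite{CM3} was to a question of White: cylindrical limits at points converging to a cylindrical singularity have the same axis as the tangent flow. Their argument now applies to Brakke flows and to all definite cross-sections.

\begin{Cor}
Let $M_s$ be an integral Brakke flow with bounded area ratios. Suppose that one tangent flow at $(0,0)$ is given by $\cC=S\times\RR^{n-k}$ with multiplicity one, where $S$ is definite. If $x_i\to0$, $s_i\to0$, $r_i\to0$ and $r_i^{-1}(M_{s_i-r_i^2}-x_i)$ converges to a measure $\Sigma$ with $F(\Sigma)\ge F(\cC)$, then $\Sigma=\cC$. In particular, the tangent flow is unique.
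\end{Cor}

\begin{proof}
With bounded area ratios, weak convergence implies convergence in $\dd$. Given a small $\epsilon>0$, choose $\bar s<0$ with $\dd(|\bar s|^{-1/2}M_{\bar s},\cC)<\epsilon$. For large $i$, the rescaled flow centered at $(x_i,s_i)$ runs from $(s_i-\bar s)^{-1/2}(M_{\bar s}-x_i)$ to $r_i^{-1}(M_{s_i-r_i^2}-x_i)$ and satisfies \eqr{e:hyp}. Therefore, \eqr{e:stay} gives $\dd(\Sigma,\cC)\le C\epsilon^\alpha$. Since $\epsilon$ is arbitrary, $\Sigma=\cC$. For the last claim, take $x_i=0$ and $s_i=0$, and use that all tangent flows have the same Gaussian area.
\end{proof}

\begin{thebibliography}{CM3}

\bibitem[A]{A} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem[ADS]{ADS} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019).

\bibitem[BL]{BL} R. Bamler and Y. Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, arXiv:2512.25050.

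\bibitem[B]{B} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem[CS]{CS} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).

\bibitem[CIM]{CIM} T. H. Colding, T. Ilmanen and W. P. Minicozzi II, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).

\bibitem[CM1]{CM1} T. H. Colding and W. P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem[CM2]{CM2} T. H. Colding and W. P. Minicozzi II, \emph{Regularity of elliptic and parabolic systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[CM3]{CM3} T. H. Colding and W. P. Minicozzi II, \emph{Quantitative uniqueness for mean curvature flow}, arXiv:2502.03634.

\bibitem[DH]{DH} W. Du and R. Haslhofer, \emph{On uniqueness and nonuniqueness of ancient ovals}, arXiv:2105.13830.

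\bibitem[E]{E} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem[FL]{FL} H. Fang and Y. Li, \emph{Volume estimates for the singular sets of mean curvature flows}, arXiv:2504.09811.

\bibitem[G]{G} S. Ghosh, \emph{Cylindrical tangent flows in mean curvature flow}, arXiv:2508.05517.

\bibitem[HH]{HH} R. Haslhofer and O. Hershkovits, \emph{Ancient solutions of the mean curvature flow}, Comm. Anal. Geom. 24 (2016).

\bibitem[H]{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[Li]{Li} Y. Li, \emph{Strong uniqueness of generalized cylindrical tangent flows}, arXiv:2611.41106.

\bibitem[O]{O} OpenAI, \emph{Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow}, preprint, 2026, github.com/openai/math.

\bibitem[Sc]{Sc} F. Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. 690 (2014).

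\bibitem[S1]{S1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem[S2]{S2} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[SWX]{SWX} A. Sun, Z. Wang and J. Xue, \emph{Passing through nondegenerate singularities of mean curvature flows}, preprint, 2025.

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, preprint, 2020.

\bibitem[W]{W} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem[Z]{Z} J. J. Zhu, \emph{\L ojasiewicz inequalities, uniqueness and rigidity for cylindrical self-shrinkers}, arXiv:2011.01633.

\end{thebibliography}

\end{document}
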